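\documentclass[11pt,a4paper,leqno]{article}

\usepackage{fullpage,amsmath,amsthm,amsfonts,latexsym,amssymb}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cU}{{\cal U}}
\newcommand{\Hhyp}{{\cal H}^{\rm hyp}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ker}{{\rm Ker}}
\newcommand{\ind}{{\rm ind}}
\renewcommand{\Re}{{\rm Re\,}}
\renewcommand{\Im}{{\rm Im\,}}

\newtheorem{Defi}{Definition}[section]
\newtheorem{Rem}[Defi]{Remark}
\newtheorem{Prop}[Defi]{Proposition}
\newtheorem{Lemma}[Defi]{Lemma}
\newtheorem{Cor}[Defi]{Corollary}
\newtheorem{Thm}[Defi]{Theorem}

\begin{document}
\title{Completely periodic translation surfaces in genus three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

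\begin{quote}
{\footnotesize {\bf Abstract}.
A translation surface is completely periodic if every direction that contains
a cylinder is filled by cylinders. Calta has classified these surfaces in
genus two, and Wright has shown that all surfaces in a $\GL_2^+(\RR)$-orbit
closure of rank one are completely periodic. We determine the orbit closures
of completely periodic surfaces in genus three. Besides those of rank one
there are precisely two, the hyperelliptic components $\Hhyp(4)$ and
$\Hhyp(2,2)$.
\newline
We also show that in all genera complete periodicity forces the Galois
conjugates of the tautological plane to be mutually orthogonal, and that in
$\Hhyp(4)$ this condition is sufficient. No completely periodic surface has a
dense orbit in a non-hyperelliptic component of a stratum.
}
\end{quote}

\section*{Introduction}
A non-zero holomorphic $1$-form $\omega$ on a compact Riemann surface $X$ of
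genus $g\geq 2$ defines a flat metric and a straight line flow in each
direction. A closed trajectory that avoids the zeros of $\omega$ lies in a
cylinder of parallel closed trajectories. A direction is {\em periodic} if
such cylinders fill the surface. We call $(X,\omega)$ {\em completely
periodic} if every direction that contains one cylinder is periodic. Veech
surfaces have this property (\cite{Ve89}). It depends only on the orbit of
$(X,\omega)$ under $\GL_2^+(\RR)$, and one would like to know which orbits
have it. See \cite{SmWe07} for this circle of problems.
\par
In genus two the answer is due to Calta (\cite{Ca04}, see also
\cite{McM03}): the completely periodic surfaces are the eigenforms for real
multiplication, including the torus covers. Lanneau and Nguyen
(\cite{LaNg16}) proved complete periodicity for Prym eigenforms. Wright
(\cite{Wr15}) found the common reason. All these surfaces have an orbit
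closure of {\em rank one}, which means that the absolute periods can be
deformed only by $\GL_2^+(\RR)$, and rank one implies complete periodicity.
\newline
This leaves the question whether the converse holds, and what replaces
Calta's theorem in genus three. The closest work in this direction is by
Hubert, Lanneau and M\"oller (\cite{HLM09}, \cite{HLM12}), who studied
periodic and non-periodic directions on genus three surfaces with cubic trace
field. If one asks moreover that parallel cylinders have commensurable moduli,
only Veech surfaces remain, by a recent theorem of Gottlieb Fenves
(\cite{GF26}). Without this extra condition we find:
\par
{\bf Theorem \ref{genus3}.} {\rm
An orbit closure in genus three is the closure of the orbit of a completely
periodic surface if and only if it has rank one or is one of the hyperelliptic
components $\Hhyp(4)$ and $\Hhyp(2,2)$.}
\par
Our tool is the plane $P=\langle \Re\omega,\Im\omega\rangle\subset
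H^1(X,\RR)$ together with its Galois conjugates. We call $P$ an
{\em eigenplane} if it is an eigenspace of a rational endomorphism that is
self-adjoint for the cup product, or equivalently if its distinct conjugates
are mutually orthogonal. The endomorphism need not respect the Hodge
structure, and its eigenvalue need not be totally real. For all genera we
show:
\par
{\bf Theorem \ref{necessary}.} {\rm
If $(X,\omega)$ is completely periodic, then $P$ is an eigenplane.}
\par
{\bf Theorem \ref{fullrank}.} {\rm
Suppose that a completely periodic surface of genus $g\geq 3$ has an orbit
closure of rank $g$, for instance a component of a stratum. Then this orbit
closure is $\Hhyp(2g-2)$ or $\Hhyp(g-1,g-1)$.}
\par
In the language of Calta and Smillie (\cite{CaSm08}), whose results imply
that a completely periodic surface is algebraically periodic, the first
theorem says that it is even completely algebraically periodic. Both proofs
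use the monodromy of the orbit closure to spread out a polynomial identity
that comes from a single cylinder.
\par
In the hyperelliptic components of genus three there is little room beside a
cylinder. Combining this with a theorem of McMullen on interval exchanges we
obtain a converse:
\par
{\bf Theorem \ref{converse}.} {\rm
A surface in $\Hhyp(4)$ is completely periodic if and only if $P$ is an
eigenplane.
\newline
On a surface in $\Hhyp(2,2)$ for which $P$ is an eigenplane, a direction that
contains a cylinder and no saddle connection between the two zeros is
periodic.}
\par
For example, a staircase made of three rectangles of area one and widths $1$,
$\sqrt[3]{2}$, $\sqrt[3]{4}$ is completely periodic and has a dense orbit in
$\Hhyp(4)$, see Section \ref{example}. We do not decide whether such surfaces
exist in the hyperelliptic components of genus $g\geq 4$.

\section{Setup}

\subsection{Periodic directions} \label{periodic}
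Fix a direction on $(X,\omega)$ and remove the zeros and the saddle
connections in this direction. Each component of what remains is either a
cylinder or a {\em minimal component}, in which every infinite half-leaf is
dense. A minimal component has positive genus. See e.g.\ \cite{MaTa02}. Every
surface contains a cylinder (\cite{Ma86}). Cylinders and saddle connections
persist under small deformations in the stratum.
\par
We write $H_F=H^1(X,F)$ for $F=\QQ,\RR,\CC$ and $\langle\cdot,\cdot\rangle$
for the cup product. The class $t_c$ dual to a closed curve $c$ is defined by
$\langle\beta,t_c\rangle=\int_c\beta$. The plane $P$ is symplectic, and we
let $\pi$ be the orthogonal projection onto $P$. More generally $p_U$ denotes
the orthogonal projection onto a symplectic subspace $U$.
\newline
Let $c$ be the core curve of a horizontal cylinder. Then $\pi t_c\neq 0$,
since $\int_c\omega\neq 0$. Moreover
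$\langle \pi t_c,t_c\rangle=\langle\pi t_c,\pi t_c\rangle=0$. Hence $\pi t_c$
is a non-zero multiple of $\Im\omega$. If the horizontal direction is
periodic, with core curves $c_j$ and heights $h_j$, then
\begin{equation}\label{cores}
\Im\omega=\sum_j h_j\, t_{c_j}.
\end{equation}

\subsection{Conjugate planes}
The group ${\rm Aut}(\CC)$ acts on $H_\CC=H_\QQ\otimes\CC$ and on its
endomorphisms, and a subspace that is stable under this group is defined over
$\QQ$. For $\xi\in H_\RR$ let $E(\xi)\subset H_\QQ$ be the smallest rational
subspace whose real span contains $\xi$. Its complexification is spanned by
the conjugates $\xi^\sigma$. Viewing $\xi$ as a map $H_1(X,\QQ)\to\RR$ we
also have
$$E(\xi)=\{\nu\circ\xi \;:\; \nu\in\Hom_\QQ(\RR,\QQ)\}.$$
The space $E(\Im\omega)$ is isotropic if and only if the Sah--Arnoux--Fathi
invariant of the horizontal direction vanishes. By (\ref{cores}) this holds
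for a periodic direction.
\par
If $A$ and $B$ are self-adjoint, then
$\langle Av,Bv\rangle=\frac12\langle v,[A,B]v\rangle$ and the bilinear form
$\langle v,[A,B]w\rangle$ is symmetric. Therefore
\begin{equation}\label{commute}
\langle Av,Bv\rangle=0 \ \text{ for all } v
\quad\Longleftrightarrow\quad AB=BA.
\end{equation}
The following lemma is a variant of results in \cite{McM03} and
\cite{CaSm08}.

\begin{Lemma}\label{eigenplane}
The following conditions are equivalent.
\begin{itemize}
\item[a)] $\pi$ commutes with $\pi^\sigma$ for all $\sigma\in{\rm Aut}(\CC)$.
\item[b)] Any two conjugates of $P_\CC$ are equal or orthogonal.
\item[c)] $P=\Ker(T-\lambda)$ for a self-adjoint endomorphism $T$ of $H_\QQ$
and some $\lambda\in\RR$.
\item[d)] $E(\pi t)$ is isotropic for all $t\in H_\QQ$.
\end{itemize}
\end{Lemma}
{\bf Proof:} Condition a) implies that any two conjugates of $\pi$ commute.
Condition d) says that $\langle\pi^\sigma t,\pi^\tau t\rangle=0$ for all
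$\sigma,\tau,t$. So they are equivalent by (\ref{commute}).
\newline
If $\pi^\sigma$ and $\pi^\tau$ commute, their product is a self-adjoint
projector onto $P^\sigma\cap P^\tau$. This intersection is thus symplectic, of
dimension $0$ or $2$, and b) follows. Assume b). The span of the finitely
many $\pi^\sigma$ is defined over $\QQ$. A general rational element $T$ of it
acts by distinct non-zero scalars on the distinct planes $P^\sigma$ and by
zero on their orthogonal complement. This gives c). Finally, under c) the map
$T-\lambda$ is invertible on $P^\perp$. Hence $\pi$ and all its conjugates are
polynomials in $T$, and a) holds. \hfill $\Box$
\par
If these conditions hold, $P$ is an {\em eigenplane}. Its field of definition
is the real number field $K=\QQ(\lambda)$.

\subsection{Orbit closures} \label{closures}
Let $G=\GL_2^+(\RR)$. By \cite{EsMi18} and \cite{EMM15} the closure $\cM$ of
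a $G$-orbit is a properly immersed connected suborbifold of the stratum, given
in period coordinates by real linear equations, and every closed invariant set
is a finite union of orbit closures. The image $V\subset H_\RR$ of the real
tangent space of $\cM$ is symplectic (\cite{AEM17}) and contains $P$. The
{\em rank} of $\cM$ is $\frac12\dim V$. Locally, the map from $\cM$ to the
Grassmannian of planes in $V$ given by $P$ is open. Let $k$ be the field of
definition of $V$. We need the following facts.

\begin{Thm}\label{facts}
Let $\cM$ be an orbit closure in genus $g$.
\begin{itemize}
\item[i)] {\rm (\cite{Wr14}, \cite{Fi16}, and \cite{Mo06} for closed orbits)}
The field $k$ is a totally real number field. The conjugates of $V$ under the
distinct embeddings of $k$ are irreducible, pairwise non-isomorphic local
systems. In particular they are mutually orthogonal and
$[k:\QQ]\cdot{\rm rank}\,\cM\leq g$.
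\item[ii)] {\rm (\cite{Fi17})} The monodromy group of $V$ is Zariski dense in
$\Sp(V)$.
\item[iii)] {\rm (\cite{Wr15})} If $\cM$ has rank one, all its surfaces are
completely periodic.
\item[iv)] {\rm (\cite{MiWr18})} If $\cM$ has rank $g$, it is a component of
a stratum or a hyperelliptic locus, i.e.\ the set of canonical double covers
of a stratum of quadratic differentials on the sphere.
\end{itemize}
\end{Thm}

We separate the sheets of $\cM$, add a level-$3$-structure and pass to a
connected component. Then $\cM$ is a connected manifold with a $G$-action and
$H^1(X,\ZZ)$ is a local system on it. A closed, invariant and nowhere dense
subset of $\cM$ has real codimension at least two, by the description of
closed invariant sets. So its complement is connected, and the fundamental
group of the complement surjects onto $\pi_1(\cM)$.
\newline
A lift of a dense orbit is still dense. In fact its closure has interior
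points, since the cover is finite, and the boundary of this closure does not
disconnect $\cM$.

\subsection{Hyperelliptic components}
A surface in $\Hhyp(2g-2)$ or $\Hhyp(g-1,g-1)$ has an involution $J$ with
$J^*\omega=-\omega$. The quotient is a sphere with a quadratic differential
that has a single zero $z$ and $2g+1$ resp.\ $2g+2$ simple poles. The double
cover is branched over the poles, and in the first case over $z$.

\begin{Lemma}\label{discs}
Fix a direction on a surface in a hyperelliptic component. Every cylinder and
every minimal component is the full preimage of an open disc in the sphere
minus $z$. This disc contains two poles in the case of a cylinder and at least
three poles in the case of a minimal component.
\end{Lemma}
{\bf Proof:} The images of the zeros and of the saddle connections in the
given direction form a connected graph, since all of them contain $z$. Its
complementary regions are discs. If such a disc contains at most one pole, its
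preimage is a union of discs, which is impossible. If it contains two poles,
the preimage is an annulus. If it contains more, the preimage is connected of
positive genus. \hfill $\Box$
\par
We will also use the classification of components in \cite{KoZo03}. A stratum
of genus $g\geq3$ has exactly one non-hyperelliptic component, unless
$g\geq 4$ and all zeros have even order. In that case there are two,
distinguished by the spin parity
\begin{equation}\label{spin}
\sum_{i=1}^g(\ind\,\alpha_i+1)(\ind\,\beta_i+1) \bmod 2 .
\end{equation}
Here $\alpha_i,\beta_i$ are simple closed curves that avoid the zeros and form
a symplectic basis, and $\ind$ is the winding number. Both parities also occur
in $\cH(4)$ and $\cH(2,2)$, where the even component is hyperelliptic.

\section{Monodromy along a dense orbit}

Let $\cM$ be the closure of the orbit of $(X,\omega)$. We often drop the form
from the notation. Each $A\in G$ gives an affine homeomorphism $X\to AX$ and
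hence a symplectic isomorphism
$$\varphi_A: H^1(X,\ZZ)\to H^1(AX,\ZZ).$$
It conjugates the projection $\pi_X$ into $\pi_{AX}$ and, being rational, it
conjugates $\pi_X^\sigma$ into $\pi_{AX}^\sigma$.
\newline
By a {\em chart} we mean a non-empty, connected and simply connected open set
$\cU\subset\cM$. We identify the cohomology groups of all surfaces in $\cU$
and let $\Gamma$ be the monodromy group of $\cM$, acting on this common
group. Put
$$\Phi(\cU)=\{\varphi_A \;:\; A\in G,\ AX\in\cU\}.$$
The next statement is an elementary relative of the results on algebraic hulls
in \cite{EFW18}.

\begin{Prop}\label{Zariski}
For every chart $\cU$ there is a $\varphi\in\Phi(\cU)$ such that the Zariski
closure of $\Phi(\cU)$ contains $\Gamma\varphi$.
\end{Prop}
{\bf Proof:} For $Y\in\cM$ let $Z(Y)\subset\Hom(H^1(X,\CC),H^1(Y,\CC))$ be
the intersection of the Zariski closures of $\Phi(\cU')$ over all charts
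$\cU'\ni Y$. Since the Zariski topology is noetherian, $Z(Y)$ equals the
closure of $\Phi(\cU')$ for all sufficiently small $\cU'$. In particular
$Z(Y')\subset Z(Y)$ for $Y'$ near $Y$. Moreover $Z$ is equivariant under $G$.
\newline
Let $\cM'$ be the set of points near which $Z$ is constant. It is open and
invariant. It meets every chart, namely in any point of the chart where $Z$ is
minimal. Hence $\cM'$ is dense, and by Section \ref{closures} it is connected
and $\pi_1(\cM')$ surjects onto $\pi_1(\cM)$. It follows that $Z(Y)$ is stable
under $\Gamma$ for $Y\in\cM'$.
\newline
Now take $Y\in\cM'\cap\cU$ and a small chart $\cU'\subset\cU$ around $Y$. The
set $\Phi(\cU')$ is not empty because the orbit of $X$ is dense. Any $\varphi$
in it lies in $Z(Y)$ and has the required property. \hfill $\Box$

\begin{Thm}\label{necessary}
If $(X,\omega)$ is completely periodic, then $P$ is an eigenplane.
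\end{Thm}
{\bf Proof:} Fix $\sigma\in{\rm Aut}(\CC)$. We have to show that $\pi$ and
$\pi^\sigma$ commute, and we may do so at any point of the orbit. If $\sigma$
is not the identity on $k$, then $P\subset V$ and $P^\sigma\subset V^\sigma$
are orthogonal by Thm.~\ref{facts} i). So suppose that $\sigma$ is the
identity on $k$. Then both $\pi$ and $\pi^\sigma$ vanish on $V^\perp$.
\newline
Choose a chart $\cU$ on which some cylinder persists, and let $t$ be dual to
its core curve. At a point $Y\in\cU$ of the orbit, the direction of this
cylinder is periodic. By Section \ref{periodic} the space $E(\pi_Y t)$ is
isotropic, so $\langle\pi_Y t,\pi_Y^\sigma t\rangle=0$. In other words
$$\langle \pi_X\varphi^{-1}t,\ \pi_X^\sigma\varphi^{-1}t\rangle=0
\quad\text{for all } \varphi\in\Phi(\cU).$$
This is a polynomial condition on $\varphi$, since $\varphi^{-1}$ is the
adjoint of $\varphi$. By Prop.~\ref{Zariski} there is a point $Y$ of the orbit
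such that the quadratic form $\langle\pi_Yv,\pi_Y^\sigma v\rangle$ vanishes on
$\Gamma t$. This form depends only on $p_Vv$. We have $p_Vt\neq0$, so
$\Gamma p_Vt$ is Zariski dense in $V$ by Thm.~\ref{facts} ii). Hence the form
is zero and we conclude by (\ref{commute}). \hfill $\Box$

\begin{Cor}\label{ranktwo}
Suppose that $(X,\omega)$ is completely periodic and that its orbit closure
$\cM$ has rank at least two. Then $P$ is not rational. If $k=\QQ$, the rank of
$\cM$ is at least three.
\end{Cor}
{\bf Proof:} If $P$ is rational, let $T=\pi$. If $P$ is not rational and $V$
is rational of dimension four, then $P$ has exactly one other conjugate, its
orthogonal complement in $V$. In this case let
$T=\lambda\pi+\lambda'(p_V-\pi)$, where $\lambda$ generates the quadratic
field $K$ and $\lambda'$ is its conjugate.
\newline
In both cases $T$ is rational. Its transports $\varphi T\varphi^{-1}$ to the
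orbit points $Y$ in a small chart have bounded denominators. They are given by
the same formula in terms of $\pi_Y$, so they are also bounded. Hence $\pi_Y$
takes only finitely many values at these points. But the planes $P_Y$ are dense
in an open subset of the Grassmannian of planes in $V$, which has positive
dimension. \hfill $\Box$
\par
In genus two this gives back the fact that completely periodic surfaces have
rank one.

\section{Separating configurations}

Let $g\geq3$. A {\em separating configuration} on a surface $Y$ of genus $g$
is one of the following.
\begin{itemize}
\item[I)] Two homologous cylinders whose core curves cut $Y$ into two pieces
of positive genus. We let $c$ be one of the core curves and $S$ one of the
pieces.
\item[II)] A cylinder with core curve $c$, and two closed saddle connections
homologous to $c$ that cut off a slit torus $S$ disjoint from $c$.
\end{itemize}
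A separating configuration persists in a neighbourhood of $Y$ in the stratum,
and the boundary of $S$ stays parallel to $c$. The genus $h$ of $S$ satisfies
$1\leq h\leq g-2$. Let $t=t_c$ and let $U\subset H_\QQ$ be the symplectic
subspace of dimension $2h$ dual to a system of handles of $S$. Then $U$ is
orthogonal to $t$, and the class dual to any closed curve in $S$ lies in
$U\oplus\QQ t$.

\begin{Prop}\label{obstruction}
If an orbit closure $\cM$ of rank $g\geq3$ contains a surface with a
separating configuration, then it is not the closure of the orbit of a
completely periodic surface.
\end{Prop}
{\bf Proof:} Suppose that the orbit of the completely periodic surface $X$ is
dense in $\cM$. By Thm.~\ref{necessary} and Cor.~\ref{ranktwo} there is a
$\sigma$ such that $P^\sigma$ is orthogonal to $P$. Let $\cU$ be a chart on
which the configuration persists and let $Y\in\cU$ be a point of the orbit.
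\newline
The direction of $c$ on $Y$ is periodic. Cutting along the boundary of $S$ we
decompose $Y$ into cylinders with core curves $c_j$, each of which is contained
in $S$ or disjoint from $S$. In the second case $p_Ut_{c_j}=0$. For two core
curves in $S$ we have
$\langle p_Ut_{c_i},p_Ut_{c_j}\rangle=\langle t_{c_i},t_{c_j}\rangle=0$. By
(\ref{cores}) the class $p_U\pi_Yt$ therefore lies in the real span of a
rational isotropic subspace. Hence
\begin{equation}\label{piece}
\langle p_U\pi_Yt,\ p_U\pi_Y^\sigma t\rangle=0 .
\end{equation}
The group $\Gamma$ is Zariski dense in $\Sp(H_\CC)$. By Prop.~\ref{Zariski}
there is thus a point $Y$ of the orbit at which (\ref{piece}) remains true when
$(t,U)$ is replaced by any translate under $\Sp(H_\CC)$. These translates are
all the pairs $(t',U')$ of a non-zero vector and a symplectic subspace of
dimension $2h$ orthogonal to it.
\newline
Take non-zero vectors $x\in P$, $y\in P^\sigma$ and
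$w\in(P\oplus P^\sigma)^\perp$, which is possible as $g\geq3$, and let
$t'=x+y+w$. Then $x=\pi_Yt'$, $y=\pi^\sigma_Yt'$ and $t'$ span an isotropic
space of dimension three. By Witt's theorem there is a symplectic basis
$e_i,f_i$ of $H_\CC$ with
$$x=e_1+e_{g-1},\qquad y=f_1-f_{g-1},\qquad t'=e_g .$$
For $U'$ spanned by $e_1,f_1,\ldots,e_h,f_h$ we get
$\langle p_{U'}x,p_{U'}y\rangle=1$, since $h\leq g-2$. This is a
contradiction. \hfill $\Box$

\begin{Lemma}\label{exist}
Every orbit closure of rank $g\geq3$, other than the hyperelliptic
components, contains a surface with a separating configuration.
\end{Lemma}
{\bf Proof:} We go through the cases of Thm.~\ref{facts} iv).
\par
Consider first the hyperelliptic locus over a stratum on the sphere with zeros
of orders $k_1,\ldots,k_s$. Such a stratum is connected, and $s\geq2$ by
hypothesis. Take horizontal cylinders $C_0,\ldots,C_s$ of increasing
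circumference. Fold the bottom of $C_0$ and the top of $C_s$, creating two
poles each. For $i\geq1$ divide the bottom of $C_i$ into $k_i+1$ segments, glue
one of them to the entire top of $C_{i-1}$ and fold each of the others in half.
This creates a zero of order $k_i$ and $k_i$ poles. Each side of the core curve
of $C_1$ contains an even number, at least four, of singularities of odd order.
So the two preimages of $C_1$ form a configuration of type I.
\newline
The principal stratum is connected and contains such a locus, with $s=g-1$.
\par
It remains to treat a non-hyperelliptic component of $\cH(m_1,\ldots,m_n)$
with $m_1\geq2$. Every component of $\cH(m_1-2,m_2,\ldots,m_n)$ contains a
surface $Y'$ with a cylinder $C$, one side of which is a single closed saddle
connection $a$ at the point $p$ of order $m_1-2$. If $m_1=2$, take for $p$ an
interior point of any cylinder. Otherwise start with a horizontally periodic
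surface and a cylinder with $p$ on its bottom. If $n \geq 2$, move $p$ slightly
upwards relative to the other zeros, so that this bottom consists of loops at
$p$. After a small generic deformation parallel loops have proportional
homology classes. Since the loops and the core curve are primitive, only one
loop is then left.
\newline
Now take a large flat torus on which the direction of $a$ is minimal. Slit it
along a segment with the same holonomy as $a$, lying inside a fundamental
parallelogram. Slit $Y'$ along $a$ and glue crosswise. The cone angle at $p$
grows by $4\pi$, so the resulting surface $Y$ lies in $\cH(m_1,\ldots,m_n)$.
The cylinder $C$ and the slit torus $S$ form a configuration of type II.
\newline
Suppose that $Y$ lies in a hyperelliptic component. By Lemma \ref{discs} the
involution preserves $C$ and $S$, and it exchanges the two sides of $C$. As one
side of $C$ is attached to $S$, so is the other. Then $C$ and $S$ fill up $Y$
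and $g=2$, a contradiction.
\newline
Finally suppose that $g\geq4$ and that all $m_i$ are even. Choose a geometric
symplectic basis on $Y'$ such that $\alpha_1$ is the core curve of $C$, the
curve $\beta_1$ crosses $a$ once and the other curves avoid $a$. On $Y$ we
continue $\beta_1$ through $S$ by going once around an end of the slit. This
changes its winding number by one. The two sides of the parallelogram complete
the basis and contribute $1$ to (\ref{spin}). Thus $Y$ has the same parity as
$Y'$. Since $Y'$ has genus at least three, both parities are obtained.
\hfill $\Box$
\par
Together with Prop.~\ref{obstruction} we have shown:

\begin{Thm}\label{fullrank}
Suppose that a completely periodic surface of genus $g\geq 3$ has an orbit
closure of rank $g$, for instance a component of a stratum. Then this orbit
closure is $\Hhyp(2g-2)$ or $\Hhyp(g-1,g-1)$.
\end{Thm}

\section{Interval exchanges of rank two}

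We take interval exchanges to be continuous from the right, and call them
minimal if all forward orbits are dense. The following statement is due to
McMullen, see \cite{McM03}, which builds on \cite{Bo88}, and \cite{McM15}. We
include a proof, since it matters that there is no hypothesis on the lengths of
the intervals.

\begin{Lemma}\label{drift}
Let $f:I\to I$ be a minimal interval exchange whose translations lie in
$\ZZ u+\ZZ v$, where $u/v$ is irrational. Let $\nu:\RR\to\QQ$ be $\QQ$-linear
with $\nu(u)=0$ and $\nu(v)=1$. Then
$$\int_I \nu(f(x)-x)\,dx\neq0 .$$
\end{Lemma}
{\bf Proof:} The integers $S_n(x)=\nu(f^n(x)-x)$ are the Birkhoff sums of the
integrand. Their steps are bounded by a constant $D$. The points $f^n(x)$ are
distinct and lie in $I$, so the sequence $S_n(x)$ takes each value at most
$|I|/|u|+1$ times. Hence $S_n(x)$ tends to $+\infty$ or to $-\infty$, and
$S_n(x)/n$ does not tend to zero. By Birkhoff's theorem it suffices to show
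that the sign of the limit does not depend on $x$.
\newline
Call the elements of $\ZZ+\frac12$ levels. The number of times that a sequence
$S_n(x)$ crosses a level is bounded independently of $x$ and of the level. Let
$m\geq1$ be the maximum. It is attained by a finite piece of some orbit, and a
whole interval of starting points shares the itinerary of this piece. By
minimality all orbits visit this interval with bounded gaps. So there is an
$L$ such that every piece of orbit of length $L$ crosses some level $m$ times.
\newline
Suppose that $S_n(x)\to+\infty$ and $S_n(y)\to-\infty$. Choose $N$ with
$S_N(y)<-DL$. By minimality there are arbitrarily large $n_0$ such that
$f^{n_0}(x)$ has the same itinerary as $y$ for $N$ steps. Take $n_0$ so large
that $S_n(x)>0$ for all $n\geq n_0$. Then
$$0<S_n(x)<S_{n_0}(x)\quad\text{for } n_0+N\leq n\leq n_0+N+L .$$
During these times some level is crossed $m$ times. The same level has already
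been crossed between the times $0$ and $n_0$. This contradicts the choice of
$m$. \hfill $\Box$
\par
In genus three, one cylinder is enough to bring the rank down to two:

\begin{Prop}\label{notone}
Let $(X,\omega)$ have genus three. Suppose that the horizontal direction
contains a cylinder and that $E(\Im\omega)$ is isotropic. Then the number of
minimal components in this direction is different from one.
\end{Prop}
{\bf Proof:} Write $\xi=\Im\omega$ and let $c_j$ and $h_j$ be the core curves
and heights of the horizontal cylinders. Suppose that there is exactly one
minimal component. Let $f$ be the first return map to a vertical segment $I$ in
its interior. It is a minimal interval exchange, say with intervals $I_i$ and
translations $\tau_i$. Let $\gamma_i$ be the closed curve that follows the flow
from a point $x\in I_i$ to $f(x)$ and returns along $I$. Then
$\xi(\gamma_i)=-\tau_i$.
\newline
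Since $\xi(c_1)=0$, every class in $E(\xi)$ is orthogonal to $t=t_{c_1}$. Thus
$E(\xi)+\QQ t$ is isotropic, of dimension at most three. The class $t$ is
non-zero and vanishes on all the $\gamma_i$. Hence the restriction of $E(\xi)$
to the span of the $\gamma_i$ has dimension at most two. This dimension is the
rank of the group generated by the $\tau_i$, so Lemma \ref{drift} applies to
$f$.
\newline
On the other hand, integration along the horizontal leaves gives
$$\langle\beta,\xi\rangle=\sum_i|I_i|\,\beta(\gamma_i)+\sum_jh_j\,\beta(c_j)
\quad\text{for all }\beta\in H_\RR .$$
The pieces of the $\gamma_i$ along $I$ contribute zero in total, because $f$
preserves Lebesgue measure. Take $\beta=\nu\circ\xi$ with $\nu$ as in the
lemma. The left hand side vanishes, since $\beta$ lies in the isotropic space
$E(\xi)$, and $\beta(c_j)=0$ for all $j$. So $\sum_i|I_i|\,\nu(\tau_i)=0$,
contradicting the lemma. \hfill $\Box$

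\section{Genus three}

\subsection{A converse}

\begin{Thm}\label{converse}
A surface in $\Hhyp(4)$ is completely periodic if and only if $P$ is an
eigenplane.
\newline
On a surface in $\Hhyp(2,2)$ for which $P$ is an eigenplane, a direction that
contains a cylinder and no saddle connection between the two zeros is periodic.
\end{Thm}
{\bf Proof:} One implication is Thm.~\ref{necessary}. Let $P$ be an eigenplane
and consider a direction that contains a cylinder but is not periodic. We may
rotate it to be horizontal. By Section \ref{periodic} and Lemma
\ref{eigenplane} d) the space $E(\Im\omega)$ is isotropic. By
Prop.~\ref{notone} there are at least two minimal components. By Lemma
\ref{discs} the quotient sphere thus contains at least $2+3+3=8$ poles. This is
impossible in $\Hhyp(4)$, where there are seven.
\newline
In $\Hhyp(2,2)$ there are eight poles. So all of them lie in the three discs,
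and one of the discs contains exactly three. Its boundary is a chain of loops
at $z$ along which the double cover is non-trivial. One of these loops lifts to
a horizontal saddle connection between the two zeros. \hfill $\Box$

\begin{Cor}
Every surface in $\Hhyp(4)$ with an affine pseudo-Anosov diffeomorphism is
completely periodic.
\end{Cor}
{\bf Proof:} If $\phi$ is such a diffeomorphism, $P$ is an eigenspace of
$\phi^*+(\phi^*)^{-1}$ by \cite{McM03}. \hfill $\Box$
\par
This applies for instance to the Thurston--Veech surfaces with dense orbit
found by Nguyen (\cite{Ng11}).

\begin{Cor}\label{rel}
Let $(X,\omega)\in\Hhyp(2,2)$ and let $P$ be an eigenplane with field $K$.
Normalize by $G$ so that the absolute periods lie in $K^2$, and let
$\rho=(\rho_1,\rho_2)$ be the period of a path between the two zeros. If
$1,\rho_1,\rho_2$ are linearly independent over $K$, then $(X,\omega)$ is
completely periodic. If $\rho\notin K^2$, at most one direction contains a
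cylinder without being periodic.
\end{Cor}
{\bf Proof:} The direction of a cylinder is the kernel of a non-zero linear
form $\ell$ with coefficients in $K$. If it is not periodic, it contains a
vector of $\rho+K^2$, so $\ell(\rho)\in K$. One such form gives a linear
relation among $1,\rho_1,\rho_2$. Two independent ones give $\rho\in K^2$.
\hfill $\Box$

\subsection{The list of orbit closures}

\begin{Thm}\label{genus3}
An orbit closure in genus three is the closure of the orbit of a completely
periodic surface if and only if it has rank one or is one of the hyperelliptic
components $\Hhyp(4)$ and $\Hhyp(2,2)$.
\end{Thm}
{\bf Proof:} Let $\cM$ be the orbit closure of a completely periodic surface.
If $\cM$ had rank two, then $k=\QQ$ by Thm.~\ref{facts} i), contradicting
Cor.~\ref{ranktwo}. If it has rank three, it is a hyperelliptic component by
Thm.~\ref{fullrank}.
\par
Conversely, all orbit closures of rank one occur by Thm.~\ref{facts} iii). Let
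$K\subset\RR$ be a cubic field that is not totally real. We identify $H_\QQ$,
as a symplectic space, with $K^2$ equipped with the trace of the determinant.
Multiplication by a generator of $K$ is self-adjoint, and its real eigenspace
is an eigenplane with field $K$. The group $\Sp(H_\QQ)$ is dense in
$\Sp(H_\RR)$, which acts transitively on symplectic planes. So eigenplanes with
field $K$ are dense in the Grassmannian, and they occur as $P$ in every
component of every stratum of genus three.
\newline
In $\Hhyp(4)$ such a surface is completely periodic by Thm.~\ref{converse}. In
$\Hhyp(2,2)$ we can vary $\rho$ in an open set while keeping the absolute
periods, and Cor.~\ref{rel} applies outside countably many lines. The orbit
closure of any of these surfaces does not have rank one, since otherwise $P=V$
and $K=k$ would be totally real. By the first part of the proof it is the whole
component. \hfill $\Box$

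\subsection{An example} \label{example}
Let $\theta=\sqrt[3]{2}$. For $i=0,1,2$ take a rectangle of width
$w_i=\theta^i$ and height $h_i=\theta^{-i}$. Stack them in this order over the
intervals
$$[0,1],\qquad [0,\theta],\qquad [1,1+\theta^2]$$
and identify the two ends of every maximal horizontal or vertical segment. The
result is a staircase with three horizontal and three vertical cylinders, which
meet in five rectangles. It has genus three and a single zero. The rotation by
$180$ degrees of each of the five rectangles defines an involution with eight
fixed points, so the surface lies in $\Hhyp(4)$.
\newline
The classes $\Re\omega$ and $\Im\omega$ are defined over $K=\QQ(\theta)$. By
(\ref{cores}) the conjugates of $\Im\omega$ are mutually orthogonal, and so are
those of $\Re\omega$. For distinct embeddings $\sigma,\tau$ of $K$ the number
$\zeta=\sigma(\theta)/\tau(\theta)$ is a primitive cube root of unity, and
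$$\langle(\Re\omega)^\sigma,(\Im\omega)^\tau\rangle
=\sum_i\sigma(w_i)\,\tau(h_i)=1+\zeta+\zeta^2=0 .$$
Hence $P$ is an eigenplane with field $K$, and the surface is completely
periodic. As $K$ is not totally real, its orbit is dense in $\Hhyp(4)$.

\begin{Rem}{\rm
It is essential that the definition of complete periodicity refers to
cylinders, and not to arbitrary closed saddle connections. Inserting a slit
torus along a $J$-invariant saddle connection of a surface in $\cH(2)$ gives a
surface in $\Hhyp(4)$ on which two homologous closed saddle connections cut off
a torus. The proof of Prop.~\ref{obstruction}, with $t$ dual to one of them,
shows that every completely periodic surface with dense orbit in $\Hhyp(4)$ has
a closed saddle connection in a non-periodic direction.
}\end{Rem}

\begin{Rem}{\rm
Two questions are not answered here. The surfaces in Cor.~\ref{rel} with
$\rho\in K^2$ form countably many orbits, and we do not know exactly which of
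them are completely periodic. This does not affect Thm.~\ref{genus3}. For
$g\geq4$, Lemma \ref{discs} leaves room for two minimal components beside a
cylinder, and the rank in the proof of Prop.~\ref{notone} may exceed two. We do
not know whether the two cases allowed by Thm.~\ref{fullrank} occur then.
}\end{Rem}

\end{document}
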